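\documentclass[a4paper,11pt,twoside]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[sc]{mathpazo}
\usepackage{enumerate}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar{\partial}}
\newcommand{\df}{\mathrm{d}}
\DeclareMathOperator{\pRe}{Re}
\DeclareMathOperator{\pIm}{Im}
\DeclareMathOperator{\tr}{tr}
\newcommand{\prodesc}[2]{\left\langle #1, #2 \right\rangle}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}
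\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Minimal surfaces of bounded index in a round sphere]{Compact minimal surfaces of bounded index and unbounded genus in a round sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C42; Secondary 58E12, 14H40}
\keywords{Minimal surfaces, Morse index, higher codimension, reflection principle}

\begin{document}

\begin{abstract}
We construct compact embedded minimal surfaces in the round sphere $\Sp^{241}$ with arbitrarily large genus and area, and with uniformly bounded index and nullity. Hence Savo's estimate of the first Betti number of a minimal hypersurface of the sphere by its index has no analogue, linear or not, in arbitrary codimension. We also obtain examples of every dimension.
\end{abstract}

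\maketitle

\section{Introduction}

How much of the topology of a minimal submanifold is controlled by its Morse index is a basic question in the variational theory of the volume. For hypersurfaces of the round sphere the answer is known. Savo~\cite{Savo}, extending an idea of Ros~\cite{Ros}, bounded the index from below by an increasing affine function of the first Betti number. In $\Sp^3$ his estimate says that a compact orientable minimal surface of genus $g\geq 1$ has index at least $4+g/2$ (see~\cite{Carlotto} for a recent improvement). Together with the theorem of Choi and Schoen~\cite{CS}, it shows that the embedded minimal surfaces of $\Sp^3$ with bounded index form a compact family. A conjecture of Schoen, Marques and Neves predicts a linear estimate for hypersurfaces of every compact manifold with positive Ricci curvature. It was proved in~\cite{ACS} for the compact rank one symmetric spaces, among others.

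Much less is known in higher codimension. Positive curvature alone is not enough, since the complex curves of a projective space minimize area. The round sphere, however, has no stable compact minimal submanifolds~\cite{Simons}. For its minimal surfaces, Ejiri and Micallef~\cite{EM} bounded the index from \emph{above} by the area and the genus. Karpukhin~\cite{Karpukhin} bounded it from below by means of the number of eigenvalues of the Laplacian less than $2$, which controls the area once the genus is fixed. Surfaces of low index in $\Sp^n$ also play a central role in the approach of Bernstein and Ketover~\cite{BK} to a conjecture of Kusner on the Willmore energy. As far as we know, the following problem has remained open: \emph{does the index of a compact minimal surface of a given round sphere bound its genus, or its area?}

We answer it in the negative. Our surfaces resemble those given by the scheme of Lawson~\cite{Lawson}, which Torralbo~\cite{Torralbo} carried over to the Berger spheres. There one finds a minimal polygon whose sides are fixed by ambient reflections, and one chooses the angles so that these reflections generate a finite group. The difficulty here is the following: \emph{even if the polygon is stable, the number of unstable directions usually grows with the number of reflected copies}. By Savo's theorem this cannot be avoided in $\Sp^3$. We will use a small triangle modelled on a holomorphic curve of a complex torus, chosen so that the curve is strictly stable, uniformly, on all the coverings induced by coverings of the torus.

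Section~\ref{sec:preliminaries} contains a formula for the second variation and some facts on the Fermat curve of degree $11$. The model surface is studied in section~\ref{sec:model} (cf.\ Proposition~\ref{prop:stability}). Sections~\ref{sec:construction} and~\ref{sec:index} prove the main result (cf.\ Theorems~\ref{tm:surfaces} and~\ref{tm:index}):
\begin{quote}
\itshape
There is a sequence of compact connected orientable minimal surfaces embedded in $\Sp^{241}$ whose genus and area tend to infinity, and whose index and nullity stay bounded.
\end{quote}
In section~\ref{sec:higher} we deduce that, in every dimension and every codimension at least $240$, the index bounds neither the first Betti number nor the volume (cf.\ Corollary~\ref{cor:higher}). We do not claim that these numbers are optimal, and our results say nothing about the conjecture for hypersurfaces.

Several ingredients come from earlier work. The comparison between the second variations of area and energy is that of~\cite{EM}. The relation between stability in flat tori and products of holomorphic differentials appears in the work of Arezzo and Micallef~\cite{AM}, and stability on coverings was studied by Fraser and Schoen~\cite{FS}. The proof of Lemma~\ref{lm:rigidity} adapts an argument with rank two bundles used in~\cite{BGN}. That a harmonic map equivariant under a triangle group is automatically conformal was exploited by Song~\cite{Song} and by Ancona, Labourie, Roig Sanchis and Toulisse~\cite{ALRT}.

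\section{Preliminaries}\label{sec:preliminaries}

\subsection{The second variation}
Let $\Phi$ be a minimal immersion of a compact surface in a sphere of radius $R$ centered at the origin. The second variation of the area along a normal field $V$ is
\[
Q(V)=\int \left(\abs{\nabla^\perp V}^2-\abs{A^V}^2-2R^{-2}\abs{V}^2\right)\df A=\int\prodesc{\cJ V}{V}\df A ,
\]
where $A^V$ is the shape operator and $\cJ$ is the Jacobi operator. The \emph{index} is the number of negative eigenvalues of $\cJ$, and the \emph{nullity} is the dimension of its kernel.

Let $\Psi$ be a conformal immersion of a Riemann surface in a Euclidean space, $z=x+iy$ a local parameter, and $X$ a map to the same space. We define the Beltrami differential
\[
B_\Psi(X)=\frac{\Psi_{\bar z}\cdot X_{\bar z}}{\abs{\Psi_z}^2}\,\df\bar z\otimes\partial_z ,
\]
where the dot is the complex bilinear extension of the Euclidean product. For a Beltrami differential $\mu$ on a compact surface we put
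\[
\norm{\mu}_\Psi^2=\int\abs{\mu}^2\abs{\Psi_z}^2\,\df x\,\df y,\qquad [\mu]_\Psi=\min_Y\norm{\mu+\db Y}_\Psi ,
\]
where $Y$ runs over the smooth vector fields of type $(1,0)$. These definitions only involve $\df\Psi$, so $\Psi$ is allowed to have periods.

\begin{lemma}\label{lm:second-variation}
Let $\Phi$ be a conformal minimal immersion of a compact Riemann surface in a sphere of radius $R$. There is a linear map $V\mapsto X$, from normal fields to fields along $\Phi$ tangent to the sphere, such that the normal part of $X$ is $V$ and
\[
Q(V)=\int\abs{\df X}^2\df A-8\,[B_\Phi(X)]_\Phi^2-2R^{-2}\int\abs{X}^2\df A .
\]
\end{lemma}

\begin{proof}
Let $X$ be any field tangent to the sphere with normal part $V$. Take a variation inside the sphere with velocity $X$ and acceleration $Z$, so that $Z\cdot\Phi=-\abs{X}^2$. As $\Phi$ is minimal, the second derivative of the area is $Q(V)$. If $S$ denotes the symmetric part of $\df\Phi\cdot\df X$, expanding the area element gives
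\[
Q(V)=\int\left(\abs{\df X}^2+(\tr S)^2-2\abs{S}^2+\prodesc{\df\Phi}{\df Z}\right)\df A .
\]
Since $\Delta\Phi=-2R^{-2}\Phi$, the last term integrates to $-2R^{-2}\int\abs{X}^2\df A$. The two middle terms add up to $-2\abs{S^\circ}^2$, where $S^\circ$ is the traceless part of $S$. From $S_{\bar z\bar z}=\Phi_{\bar z}\cdot X_{\bar z}$ we get $2\int\abs{S^\circ}^2\df A=8\norm{B_\Phi(X)}_\Phi^2$.

Finally, for $X=V+Y\Phi_z+\bar Y\Phi_{\bar z}$ we have $B_\Phi(X)=B_\Phi(V)+\db Y$. We choose $Y$, linearly in $V$, so that the norm of this differential is least.
\end{proof}

\subsection{The Fermat curve}
Let $\cC$ be the plane curve $x_0^{11}+x_1^{11}+x_2^{11}=0$, which has genus $45$, and let $K$ be its canonical bundle. We will use two classical results. The first one is a case of Max Noether's theorem on plane curves (cf.\ \cite{Hartshorne,ELMS}), and the second one is due to Segre and Nagata~\cite{Nagata}.

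\begin{theorem*}~
\begin{enumerate}[(A)]
\item The curve $\cC$ has gonality $10$ and Clifford index $7$. That is, a line bundle $M$ of degree at most $9$ has $h^0(M)\leq1$, and if $h^0(M)\geq2$ and $h^1(M)\geq 2$ then $2h^0(M)\leq\deg M-5$.
\item A rank two bundle $F$ on a curve of genus $g$ has a line subbundle of degree at least $(\deg F-g)/2$.
\end{enumerate}
\end{theorem*}

The diagonal matrices whose entries are $11$-th roots of unity induce a group $G$ of automorphisms of $\cC$, of order $N=121$. The quotient $\cC/G$ is a sphere with three branch points of order $11$. The forms
\begin{equation}\label{eq:forms}
x_0^{a_0-1}x_1^{a_1-1}x_2^{a_2-1}\,\frac{x_0\,\df x_1-x_1\,\df x_0}{x_2^{10}},\qquad a_i\geq1,\quad a_0+a_1+a_2=11,
\end{equation}
are a basis of $H^0(K)$, and $\mathrm{diag}(\zeta_0,\zeta_1,\zeta_2)$ multiplies them by $\zeta_0^{a_0}\zeta_1^{a_1}\zeta_2^{a_2}$. These $45$ characters and their conjugates are pairwise distinct.

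Let $\sigma=\mathrm{diag}(1,\zeta,\zeta^{-1})$ with $\zeta=e^{2\pi i/11}$. It generates a group acting freely on $\cC$, whose quotient $\cC_0$ has genus $5$. We set
\[
W=(1-\sigma^*)H^0(K),\qquad W_\R=\{\pRe\omega:\,\omega\in W\}=(1-\sigma^*)H^1(\cC,\R),
\]
identifying real cohomology classes with harmonic forms. The space $W$ is spanned by the forms~\eqref{eq:forms} with $a_1\neq a_2$. We call them $\omega_1,\dots,\omega_{40}$, and we call $\chi_1,\dots,\chi_{40}$ their characters. Notice that $W_\R$ is a rational subspace of dimension $80$. We also consider the group of line bundles
\[
P=\{\sigma_*M\otimes M^{-1}:\,\deg M=0\}.
\]

\begin{lemma}\label{lm:curve}~
\begin{enumerate}[(i)]
\item For every effective divisor $D$ of degree $2$, the restriction $W\to H^0(K|_D)$ is onto. In particular $W$ has no base points.
\item If $\cO(p'-p)\in P$ then $p=p'$.
\item If $c$ is a path in $\cC$ and $\int_c\omega=0$ for all $\omega\in W$, then $c$ is closed.
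\end{enumerate}
\end{lemma}

\begin{proof}
(i) Otherwise there is a non-zero functional on $H^0(K)$ which factors through $H^0(K|_D)$ and vanishes on $W$. It is $\sigma$-invariant, so it also factors through $H^0(K|_{D'})$ for $D'=\sigma^jD$, and we can choose $j$ so that $D$ and $D'$ are disjoint. By (A) and the Riemann--Roch theorem, $H^0(K)\to H^0(K|_D)\oplus H^0(K|_{D'})$ is onto. So the functional is zero, a contradiction.

(ii) This is the standard argument on the kernel of the norm map (cf.\ \cite{Mumford}). Write $\cO(p'-p)=\sigma_*M\otimes M^{-1}$. The norm of this bundle on $\cC_0$ is trivial and $\cC_0$ has positive genus, so $p'=\sigma^jp$ with $0\leq j<11$. Let $D=\sum_{0\leq i<j}\sigma^ip$. Then $\sigma D-D=p'-p$, so $\cO(D)\otimes M^{-1}$ is isomorphic to its image by $\sigma$. As $\sigma$ generates a cyclic group acting freely, this bundle descends to $\cC_0$. Its degree $j$ is then a multiple of $11$, so $j=0$.

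(iii) Let $\partial c=p'-p$. All holomorphic forms have zero integral over $c-\sigma c$. By Abel's theorem $p'+\sigma p$ is linearly equivalent to $p+\sigma p'$, and by (A) both divisors coincide. Since $\sigma p\neq p$, we get $p=p'$.
\end{proof}

\section{A uniformly stable periodic minimal surface}\label{sec:model}

The forms $\pRe\sum c_a\omega_a$ with real $c_a$ are the elements of $W_\R$ invariant under the complex conjugation of $\cC$, so they form a rational subspace. We fix one of them, $\xi$, with integer periods and with all $c_a\neq0$. Rescaling the $\omega_a$ we may write $\xi=\pRe\sum\omega_a$. If $G=\{\tau_1,\dots,\tau_N\}$, we put
\[
\xi_j=\tau_j^*\xi=\pRe\sum_a\chi_a(\tau_j)\,\omega_a\in W_\R .
\]
Write $\cC=\h^2/\Gamma_{\cC}$ and let $u:\h^2\to\R^N$ satisfy $\df u_j=\xi_j$. We regard each $\chi_a$ as a vector of $\C^N$. The orthogonality of characters gives $\chi_a\cdot\chi_b=0$ and $\chi_a\cdot\bar\chi_b=N\delta_{ab}$. Hence
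\[
E=\Bigl\{\pRe\sum_a z_a\chi_a:\,z_a\in\C\Bigr\}\subset\R^N
\]
is a copy of $\C^{40}$ with a multiple of its usual metric, and $u$ is a holomorphic curve in a translate of $E$. Denoting also by $\omega_a$ the coefficient of $\omega_a$ in a local parameter,
\begin{equation}\label{eq:uz}
u_z=\frac12\sum_a\omega_a\chi_a,\qquad \abs{u_z}^2=\frac N4\sum_a\abs{\omega_a}^2 .
\end{equation}
So $u$ is a conformal immersion by Lemma~\ref{lm:curve}.(i). Let $g$ be the metric that it induces on $\cC$. Unless otherwise stated, lengths and norms on $\cC$ and its coverings refer to $g$, and $\norm{\cdot}$ is the $L^2$ norm.

For $q\in\N$ we define
\[
\eps=\frac{2\pi}{q},\qquad \Gamma_q=\Bigl\{\gamma\in\Gamma_{\cC}:\,\int_\gamma\xi_j\in q\Z\text{ for all }j\Bigr\},\qquad \Sigma_q=\h^2/\Gamma_q .
\]
Thus $\Sigma_q$ is a finite abelian covering of $\cC$. The aim of this section is to show that $u$ is strictly stable on $\Sigma_q$, in a sense that is uniform in $q$. We begin with the algebraic part. A class $e\in H^1(K^{-1}\otimes L)$ defines, by cup product, a linear map $H^0(K)\to H^1(L)$ that we also call $e$.

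\begin{lemma}\label{lm:rigidity}
Let $L\in P$ and let $e\in H^1(K^{-1}\otimes L)$ be non-zero.
\begin{enumerate}[(a)]
\item If $L$ is not trivial, then $e(W)\neq0$.
\item If $L$ is trivial, there is no $\omega\in W$ such that $e(W)\subseteq\C\,[\bar\omega]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (a) or (b) fails, and let $0\to L\to F\to K\to0$ be the non-split extension defined by $e$. The image of $H^0(F)$ in $H^0(K)$ is $\ker e$. Therefore $h^0(F)=h^0(L)+\dim\ker e\geq40$ in both cases.

As $\deg F=88$, by (B) there is a line subbundle of $F$ of degree at least $22$. It cannot be contained in $L$, so it is mapped isomorphically onto $K(-D)\subseteq K$, for an effective divisor $D$ of degree $\delta\leq66$. We have $\delta\geq1$ because the extension does not split. From the exact sequence
\begin{equation}\label{eq:sequence}
0\to K(-D)\to F\to L(D)\to0
\end{equation}
and the Riemann--Roch theorem we obtain $40\leq 44-\delta+h^0(\cO(D))+h^0(L(D))$, that is,
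\begin{equation}\label{eq:count}
\delta-4\leq h^0(\cO(D))+h^0(L(D)).
\end{equation}
If $10\leq\delta\leq66$, every line bundle $M$ of degree $\delta$ satisfies $2h^0(M)\leq\delta-5$. This is clear if $h^0(M)\leq1$. If $h^1(M)\leq1$ then $2h^0(M)\leq2\delta-86\leq\delta-20$. The remaining case is (A). This contradicts~\eqref{eq:count}, so $\delta\leq9$, and then $h^0(L(D))\leq1$ by (A).

In case (a) we have $W\subseteq\ker e$. By~\eqref{eq:sequence}, the space $H^0(K(-D))$ has codimension at most $h^0(L(D))$ in $\ker e$. So the restriction of $W$ to $D$ has rank at most $h^0(L(D))\leq1$. Lemma~\ref{lm:curve}.(i) implies that $D$ is a point $p$ and that $h^0(L(p))=1$. Thus $L=\cO(p'-p)$ for some $p'$, and $L$ is trivial by Lemma~\ref{lm:curve}.(ii), a contradiction.

In case (b) the section of $F$ coming from $L=\cO$ has non-zero image in $H^0(\cO(D))$, which is one-dimensional. Hence $H^0(F)=H^0(K(-D))\oplus H^0(\cO)$ and $\ker e=H^0(K(-D))$. As $e$ has rank at most one on $W$, again $D$ is a point $p$. Under the Serre duality $H^1(\cO)=H^0(K)^*$, the map $e$ is a symmetric bilinear form with kernel $H^0(K(-p))$. So its image is the line spanned by the evaluation at $p$. This line is $e(W)$, because $p$ is not a base point of $W$. But for $\omega\in W$ the class $[\bar\omega]$ annihilates the $\sigma$-invariant forms, which would then all vanish at $p$. This is impossible, since they are the pull-backs of the holomorphic forms of $\cC_0$ by an unramified covering.
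\end{proof}

\begin{remark}
Part (a) would be false for the whole Jacobian of $\cC$, because of the bundles $\cO(p'-p)$. This is the reason for discarding the five $\sigma$-invariant forms.
\end{remark}

For $\eta\in W_\R$, the operator $\db_\eta=\db+i\eta^{0,1}$ defines a holomorphic structure $L_\eta$ on the trivial line bundle, and $L_\eta\in P$. Consider the lattice $\cL=W_\R\cap H^1(\cC,2\pi\Z)$. The bundle $L_\eta$ is holomorphically trivial exactly when $\eta\in\cL$. Adding an element of $\cL$ to $\eta$ conjugates $\db_\eta$ by a function of modulus one. So we may always take $\eta$ in the compact set $\cD$ of those points of $W_\R$ whose distance to $\cL$ is $\norm{\eta}$.

The characters of $\Gamma_{\cC}/\Gamma_q$ have the form $\gamma\mapsto\exp(i\int_\gamma\eta)$, with $\eta$ an integer combination of the $\eps\xi_j$. Since $2\pi=q\eps$, we can represent each of them by an element
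\begin{equation}\label{eq:characters}
\eta\in\cD\cap\eps H^1(\cC,\Z).
\end{equation}
Every complex function or tensor on $\Sigma_q$ is an orthogonal sum of terms $e^{i\int\eta}f$, one for each character, with $f$ defined on $\cC$. On such a term $\db$ acts as $\db_\eta$.

We claim that there is $c_0>0$ such that, for every $\eta\in\cD$ and every function $f$ on $\cC$ with mean value $f_0$,
\begin{equation}\label{eq:coercive}
\norm{\db_\eta f}\geq c_0\left(\norm{\eta}\,\abs{f_0}+\norm{f-f_0}_{H^1}\right).
\end{equation}
Indeed, $\db_\eta f=\db(f-f_0)+if_0\,\eta^{0,1}+i(f-f_0)\eta^{0,1}$. The first two terms are orthogonal, and the third one is absorbed by the first when $\eta$ is small. For $\eta\in\cD$ outside a neighborhood of $0$, the operators $\db_\eta$ form a compact family of injective elliptic operators. This proves the claim.

\begin{lemma}\label{lm:spectrum}
For each $s>0$, the number of eigenvalues of the Laplacian of $(\Sigma_q,g)$ in $[0,s\eps^2]$ is bounded independently of $q$.
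\end{lemma}

\begin{proof}
We may assume that $q$ is large. By~\eqref{eq:coercive} there is $c>0$ such that, on the summand corresponding to $\eta$, the first eigenvalue is at least $c\norm{\eta}^2$ and the second one is at least $c$. So each summand contributes at most one eigenvalue, and only if $\norm{\eta/\eps}^2\leq s/c$. By~\eqref{eq:characters}, $\eta/\eps$ lies in a fixed lattice.
\end{proof}

\begin{proposition}\label{prop:stability}
There is $\kappa\in(0,1)$ such that, for every $q$ and every smooth map $v:\Sigma_q\to\R^N$,
\[
8\,[B_u(v)]_u^2\leq\kappa\,\norm{\df v}^2 .
\]
\end{proposition}

\begin{proof}
Let $\Pi_\eta$ be the orthogonal projection of the $(0,1)$-forms on $\cC$ onto the image of $\db_\eta$. We say that a Beltrami differential $\mu$ is \emph{$\eta$-harmonic} if it is orthogonal, for $\norm{\cdot}_u$, to all the $\db_\eta Y$. First we show that there is $\kappa<1$ such that
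\begin{equation}\label{eq:projection}
\sum_a\norm{\Pi_\eta(\mu\,\omega_a)}^2\leq\kappa\sum_a\norm{\mu\,\omega_a}^2
\end{equation}
for every $\eta\in\cD$ and every $\eta$-harmonic $\mu$.

If not, there are $\eta_n\to\eta$ in $\cD$, $\eta_n$-harmonic differentials $\mu_n$ with $\norm{\mu_n}_u=1$, and functions $f_{n,a}$ such that
\[
\norm{\mu_n\omega_a-\db_{\eta_n}f_{n,a}}\to0 .
\]
By ellipticity a subsequence of $\mu_n$ converges smoothly to an $\eta$-harmonic $\mu\neq0$. It represents a non-zero class $e\in H^1(K^{-1}\otimes L_\eta)$.

If $\eta\neq0$, the $f_{n,a}$ are bounded in $H^1$ by~\eqref{eq:coercive}. Taking weak limits, every $\mu\,\omega_a$ is in the image of $\db_\eta$. This contradicts Lemma~\ref{lm:rigidity}.(a).

If $\eta=0$, let $m_{n,a}$ be the mean value of $f_{n,a}$. By~\eqref{eq:coercive}, $f_{n,a}-m_{n,a}$ is bounded in $H^1$ and $m_{n,a}\norm{\eta_n}$ is bounded. Passing to a subsequence, either all the $\eta_n$ vanish or $\eta_n^{0,1}/\norm{\eta_n}$ converges to $\bar\omega$ for some $\omega\in W$. In both cases we get $\mu\,\omega_a=\db f_a+m_a\bar\omega$ for some functions $f_a$, some constants $m_a$ and a form $\omega\in W$ independent of $a$. This contradicts Lemma~\ref{lm:rigidity}.(b), and~\eqref{eq:projection} is proved.

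Decomposing by characters, \eqref{eq:projection} also holds on $\Sigma_q$, with $\eta=0$ and the same $\kappa$. Now write the component of $v$ in $E$ as $\pRe\sum f_a\chi_a$. By~\eqref{eq:uz},
\[
u_{\bar z}\cdot v_{\bar z}=\frac N4\sum_a\bar\omega_a\,(f_a)_{\bar z}.
\]
So, for a harmonic Beltrami differential $\mu$ on $\Sigma_q$, the Hermitian product of $B_u(v)$ and $\mu$ satisfies
\[
\Bigl\lvert\frac N4\sum_a\int (f_a)_{\bar z}\,\overline{\mu\,\omega_a}\,\df x\,\df y\Bigr\rvert
\leq\sqrt\kappa\,\Bigl(\frac N4\sum_a\int\abs{(f_a)_{\bar z}}^2\,\df x\,\df y\Bigr)^{1/2}\norm{\mu}_u .
\]
The supremum of the left-hand side over the harmonic $\mu$ of norm one is $[B_u(v)]_u$. Finally, on a compact surface $\abs{f_z}^2$ and $\abs{f_{\bar z}}^2$ have the same integral, so
\[
\norm{\df v}^2=4\int\abs{v_z}^2\,\df x\,\df y\geq2N\sum_a\int\abs{(f_a)_{\bar z}}^2\,\df x\,\df y .
\]
The last two inequalities give the result.
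\end{proof}

\section{Compact minimal surfaces with arbitrarily large genus}\label{sec:construction}

We now bend the periodic surface $u$ into a sphere of $\C^N$. The translations will become rotations by multiples of the angle $\eps=2\pi/q$. This angle plays the role of the angles $\pi/(m+1)$ in the polygons of~\cite{Lawson,Torralbo}: it makes the group of reflections finite.

\subsection{Choosing the polygon}
The group generated by $G$ and the complex conjugation acts on $\cC$, and the quotient is a triangle. Its lifts to $\h^2$ form the group $\Gamma$ generated by the reflections in the sides of a geodesic triangle $T$ with three angles $\pi/11$. Let $r\in\Gamma$ be a reflection that lifts the conjugation, and let $\Gamma_1$ be the group generated by $\Gamma_{\cC}$ and $r$. If $\gamma_j\in\Gamma$ is a lift of $\tau_j$, then $\Gamma$ is the disjoint union of the cosets $\Gamma_1\gamma_j$.

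Let $\varphi:\h^2\to\R$ be a primitive of $\xi$. As $r^*\xi=\xi$ and $r$ has fixed points, $\varphi\circ r=\varphi$. So $\varphi\circ\gamma-\varphi$ is an integer constant for every $\gamma\in\Gamma_1$. We may take $u_j=\varphi\circ\gamma_j$.

Given a $\Gamma_1$-invariant function $\psi:\h^2\to\C$, we define
\begin{equation}\label{eq:ansatz}
w_j=(\varphi+\psi)\circ\gamma_j,\qquad \Phi=\frac1\eps\left(e^{i\eps w_1},\dots,e^{i\eps w_N}\right):\h^2\to\C^N .
\end{equation}
The group $\Gamma$ permutes the $w_j$ up to adding integers, in a way that does not depend on $\psi$. Therefore $\Phi\circ\gamma=\rho(\gamma)\Phi$, where $\rho:\Gamma\to\mathrm U(N)$ is a representation by monomial matrices whose non-zero entries are $q$-th roots of unity. In particular $\rho(\Gamma)$ is finite. For $\gamma\in\Gamma_{\cC}$, the matrix $\rho(\gamma)$ is diagonal with entries $\exp(i\eps\int_\gamma\xi_j)$. So $\Gamma_q=\Gamma_{\cC}\cap\ker\rho$, and $\Phi$ is defined on $\Sigma_q$.

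The images under $\rho$ of the three generators of $\Gamma$ act on any sphere centered at the origin as geodesic reflections across three great subspheres. We look for a minimal triangle $\Phi(T)$ with one side on each of them.

\subsection{Solving the boundary problem}
In this subsection we use the hyperbolic metric, and $\prodesc{\,}{\,}$ is complex bilinear on $1$-forms. For a real parameter $\eps$ and $w=\varphi+\psi$, the function
\[
e_\eps(\psi)=\frac{\sum_je^{-2\eps\pIm w_j}\abs{\df w_j}^2}{\sum_je^{-2\eps\pIm w_j}}
\]
is $\Gamma$-invariant. Consider the equation
\begin{equation}\label{eq:scalar}
\Delta\psi+i\eps\bigl(\prodesc{\df w}{\df w}-e_\eps(\psi)\bigr)=c .
\end{equation}
The unknowns are a constant $c\in\C$ and a $\Gamma_1$-invariant function $\psi$ of class $C^{2,\alpha}$ with zero mean. For $\eps=0$ the equation reads $\Delta\psi-c=0$, and $(\psi,c)\mapsto\Delta\psi-c$ is an isomorphism onto the $\Gamma_1$-invariant functions of class $C^{0,\alpha}$. By the implicit function theorem there is a solution for every small $\eps$, with $\psi\to0$ in $C^{2,\alpha}$ as $\eps\to0$. It is smooth by elliptic regularity.

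From now on $\eps=2\pi/q$ with $q$ large, and $\Phi=\Phi_q$ is the map~\eqref{eq:ansatz} given by this solution. We write $o(1)$ for quantities that tend to zero uniformly as $q\to\infty$.

\begin{lemma}\label{lm:minimal}
For $q$ large, $\Phi$ is a conformal minimal immersion of $\Sigma_q$ in a sphere of radius $R=(1+o(1))\sqrt N/\eps$. The induced metric is $(1+o(1))\,g$.
\end{lemma}

\begin{proof}
We have $\Delta\Phi_j=i\eps\Phi_j(\Delta w_j+i\eps\prodesc{\df w_j}{\df w_j})$ and $\abs{\df\Phi}^2=\eps^2e_\eps(\psi)\abs{\Phi}^2$. Since $\varphi$ is harmonic, \eqref{eq:scalar} gives
\[
\Delta\Phi+\frac{\abs{\df\Phi}^2}{\abs{\Phi}^2}\,\Phi=\beta\,\Phi,\qquad\beta=i\eps c .
\]
Hence $\Delta\abs{\Phi}^2=2\pRe\beta\,\abs{\Phi}^2$. Integrating over $\Sigma_q$ we get $\pRe\beta=0$, so $\abs{\Phi}$ is a constant $R$. The Euclidean product of $\Delta\Phi$ and $i\Phi$ is a divergence, and it equals $R^2\pIm\beta$. So $\beta=0$ and $\Phi$ is a harmonic map to the sphere of radius $R$.

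Its Hopf differential is holomorphic and descends to a $G$-invariant quadratic differential on $\cC$. This defines a quadratic differential on the sphere $\cC/G$ with at most three poles, all of them simple, which must be zero. Thus $\Phi$ is conformal. The remaining assertions follow from $\eps\abs{\Phi_j}=1+o(1)$, $\df\Phi_j=i\eps\Phi_j\,\df w_j$ and $\df w_j=\xi_j+o(1)$.
\end{proof}

By equivariance, the minimal triangle $\Phi(T)$ meets the three great subspheres orthogonally along its sides, and $\Phi(\Sigma_q)$ is obtained from it by successive reflections.

\subsection{Generating the surface}
Let $\Lambda\subset\Z^N$ be the group of periods of $u$. It spans $E$, so $E$ is a rational subspace and $\Lambda$ has finite index $d$ in the lattice $\Lambda'=E\cap\Z^N$. We take $q$ to be a multiple of $d$. Then $q\Lambda'\subseteq\Lambda$, and the covering $\Sigma_q\to\cC$ has degree $[\Lambda:q\Lambda']=q^{80}/d$. We have arrived at the following result.

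\begin{theorem}\label{tm:surfaces}
For every large enough multiple $q$ of $d$, the map $\Phi_q/R$ is a minimal embedding of $\Sigma_q$ in the unit sphere $\Sp^{241}$. Its genus is $1+44\,q^{80}/d$ and its area is $(A+o(1))\,q^{78}$, for a constant $A>0$.
\end{theorem}

\begin{proof}
The genus and the area follow from the degree of the covering and Lemma~\ref{lm:minimal}. It remains to see that $\Phi$ is injective on $\Sigma_q$.

Let $\pi_E$ be the orthogonal projection onto $E$. By Lemma~\ref{lm:curve}.(i) and (iii), $\pi_E\circ u$ induces an embedding of $\cC$ in the torus $E/\Lambda$. Put $\hat u=(\pRe w_1,\dots,\pRe w_N)$. The difference $\hat u-u$ is defined on $\cC$ and tends to zero in $C^1$. So $\pi_E\circ\hat u$ also induces an embedding of $\cC$ in $E/\Lambda$ when $q$ is large.

Suppose that $\Phi(p)=\Phi(p')$ with $p,p'\in\h^2$. Then $\hat u(p)-\hat u(p')=q\nu$ for some $\nu\in\Z^N$. As $u(p)-u(p')\in E$, the distance from $\nu$ to $E$ is $o(1)$. Since $E$ is rational, the points of $\Z^N\setminus E$ are at a distance from $E$ that is bounded below. Hence $\nu\in\Lambda'$ and $q\nu\in\Lambda$. By the previous paragraph $p'=\gamma p$ for some $\gamma\in\Gamma_{\cC}$. The diagonal matrix $\rho(\gamma)$ then fixes $\Phi(p)$, none of whose coordinates vanishes. So $\rho(\gamma)$ is the identity and $\gamma\in\Gamma_q$.
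\end{proof}

\section{The index of the surfaces}\label{sec:index}

We are going to compare the second variation of $\Phi$ with that of $u$, using a frame that rotates with the surface. In this section $\C^N$ is regarded as the Euclidean space $\R^{2N}$, and $C$ denotes constants independent of $q$.

Let $V$ be a normal field of $\Phi$ in the sphere of radius $R$, and let $X$ be the field given by Lemma~\ref{lm:second-variation}. Let $U$ be the diagonal matrix with entries $i\eps\Phi_j$. It is defined on $\Sigma_q$ and it is an isometry up to an error $o(1)$. We define $v:\Sigma_q\to\C^N$ by $X=Uv$. The map $V\mapsto v$ is linear and injective.

\begin{proposition}\label{prop:comparison}
For $q$ large and every normal field $V$,
\begin{align}
Q(V)&\geq\frac{1-\kappa}{2}\,\norm{\df v}^2-C\eps^2\norm{v}^2,\label{eq:main}\\
\norm{v}^2&\leq C\left(\norm{\df v}^2+\norm{V}^2\right).\label{eq:poincare}
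\end{align}
\end{proposition}

\begin{proof}
Differentiating, $\df X_j=i\eps\Phi_j(\df v_j+i\eps v_j\,\df w_j)$. So we have, pointwise,
\begin{equation}\label{eq:frame}
\df\Phi=U\bigl(\df u+o(1)\bigr),\qquad \abs{\df X-U\df v}\leq C\eps\abs{v}.
\end{equation}
It follows that
\[
\norm{\df X}\geq(1-o(1))\norm{\df v}-C\eps\norm{v},\qquad
\abs{B_\Phi(X)-B_u(\pRe v)}\leq o(1)\abs{\df v}+C\eps\abs{v}.
\]
The immersions $\Phi$ and $u$ induce the same conformal structure on $\Sigma_q$, and the norms $\norm{\cdot}_\Phi$ and $\norm{\cdot}_u$ agree up to a factor $1+o(1)$. So the same is true of $[\,\cdot\,]_\Phi$ and $[\,\cdot\,]_u$. By Proposition~\ref{prop:stability},
\[
\sqrt8\,[B_\Phi(X)]_\Phi\leq(\sqrt\kappa+o(1))\norm{\df v}+C\eps\norm{v}.
\]
We insert these estimates in Lemma~\ref{lm:second-variation}, recalling that the Dirichlet integral is conformally invariant and that $R^{-2}\leq C\eps^2$. Absorbing the terms $\eps\norm{v}\norm{\df v}$ by Young's inequality, we obtain~\eqref{eq:main}.

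Let now $v^\perp$ be the component of $v$ orthogonal to the tangent plane of $u$. No non-zero vector belongs to all these planes. Indeed, they are complex lines of $E$, and by Lemma~\ref{lm:curve}.(i) they do not all coincide. By Rellich's theorem, on a compact fundamental polygon of $\Gamma_{\cC}$ we therefore have
\[
\int\abs{v}^2\leq C\int\left(\abs{\df v}^2+\abs{v^\perp}^2\right).
\]
As $\df u$ is $\Gamma_{\cC}$-invariant, we may add this inequality over the copies of the polygon that tile $\Sigma_q$. Finally $X-V$ is tangent to $\Phi$, so~\eqref{eq:frame} gives $\abs{v^\perp}\leq2\abs{V}+o(1)\abs{v}$. This proves~\eqref{eq:poincare}.
\end{proof}

\begin{theorem}\label{tm:index}
Consider the surfaces $\Sigma_q\subset\Sp^{241}$ of Theorem~\ref{tm:surfaces}. Their Jacobi operators are bounded from below uniformly in $q$. For each $\lambda\geq0$, the number of eigenvalues not greater than $\lambda$, both of the Jacobi operator and of the Laplacian, is bounded independently of $q$. In particular, the index and the nullity of $\Sigma_q$ are uniformly bounded.
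\end{theorem}

\begin{proof}
It is enough to consider $q$ large. Passing from the sphere of radius $R$ to the unit sphere multiplies the eigenvalues by $R^2=(N+o(1))\eps^{-2}$. So the assertion on the Laplacian follows from Lemmas~\ref{lm:spectrum} and~\ref{lm:minimal}.

Substituting~\eqref{eq:poincare} in~\eqref{eq:main} gives $Q(V)\geq-C\eps^2\norm{V}^2$ for $q$ large, which is the uniform lower bound.

Let $\mathcal V$ be the space spanned by the eigensections whose eigenvalue, on the unit sphere, is at most $\lambda$. For $V\in\mathcal V$ we have $Q(V)\leq C\lambda\eps^2\norm{V}^2$, and $\abs{V}\leq\abs{X}\leq2\abs{v}$. Then~\eqref{eq:main} yields
\[
\norm{\df v}^2\leq s\,\eps^2\norm{v}^2,\qquad s=C(1+\lambda).
\]
As $V\mapsto v$ is linear and injective, the min-max principle shows that $\dim\mathcal V$ is at most $2N$ times the number of eigenvalues of the Laplacian of $(\Sigma_q,g)$ in $[0,s\eps^2]$. Lemma~\ref{lm:spectrum} finishes the proof.
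\end{proof}

\section{Minimal submanifolds of higher dimension}\label{sec:higher}

The spectral bounds of Theorem~\ref{tm:index} are inherited by the minimal products with round spheres (cf.\ \cite{CH} for this construction). So the phenomenon is not special to surfaces.

\begin{corollary}\label{cor:higher}
For every $n\geq2$ and every $\ell\geq240$ there is a sequence of compact connected orientable $n$-dimensional minimal submanifolds embedded in $\Sp^{n+\ell}$ whose first Betti number and volume tend to infinity, and whose index and nullity stay bounded.
\end{corollary}

\begin{proof}
For $n=2$ we place $\Sp^{241}$ in $\Sp^{2+\ell}$ as a great subsphere. On each new normal direction the Jacobi operator is $-\Delta-2$, and Theorem~\ref{tm:index} applies.

For $n=k+2$ with $k\geq1$, we embed $M_q=\Sigma_q\times\Sp^k$ in $\Sp^{n+240}\subseteq\Sp^{n+\ell}$ by
\[
(p,y)\mapsto\left(\sqrt{2/n}\;p,\ \sqrt{k/n}\;y\right).
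\]
This embedding is minimal, and its first Betti number and volume tend to infinity with $q$. The normal bundle is the sum of three parallel subbundles: the normal bundle of $\Sigma_q$ in $\Sp^{241}$, the line spanned by $\nu=(\sqrt{k/n}\,p,-\sqrt{2/n}\,y)$, and a trivial totally geodesic one.

The shape operator of $\nu$ is a multiple of the identity on each factor, and $\abs{A^\nu}^2=n$. The shape operators of the first subbundle are traceless on $T\Sigma_q$ and vanish on $T\Sp^k$, so they are orthogonal to $A^\nu$. Hence the Jacobi operator of $M_q$ preserves the three subbundles, and on them it equals, respectively,
\[
\frac n2\,\cJ_{\Sigma_q}-\frac nk\,\Delta_{\Sp^k},\qquad-\Delta_{M_q}-2n,\qquad-\Delta_{M_q}-n ,
\]
where $\Delta_{M_q}=\frac n2\Delta_{\Sigma_q}+\frac nk\Delta_{\Sp^k}$. Separating variables and using both assertions of Theorem~\ref{tm:index}, each of these operators has a bounded number of non-positive eigenvalues.
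\end{proof}

\begin{remark}
Let $n_0$ be the least dimension of a round sphere containing compact minimal surfaces of bounded index and unbounded genus. By~\cite{Savo} and Theorem~\ref{tm:index}, for orientable surfaces $4\leq n_0\leq241$. We do not know whether $n_0=4$. Our bound for the index is not explicit either, since the constant $\kappa$ of Proposition~\ref{prop:stability} comes from a compactness argument.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ACS} L. Ambrozio, A. Carlotto and B. Sharp, \emph{Comparing the Morse index and the first Betti number of minimal hypersurfaces}, J. Differential Geom. \textbf{108} (2018).

\bibitem{ALRT} M. Ancona, F. Labourie, A. Roig Sanchis and J. Toulisse, \emph{Minimal surfaces with negative curvature in large dimensional spheres}, preprint (2025).

\bibitem{AM} C. Arezzo and M. Micallef, \emph{Minimal surfaces in flat tori}, Geom. Funct. Anal. \textbf{10} (2000).

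\bibitem{BGN} M. A. Barja, V. Gonz\'alez-Alonso and J. C. Naranjo, \emph{Xiao's conjecture for general fibred surfaces}, J. Reine Angew. Math. \textbf{739} (2018).

\bibitem{BK} J. Bernstein and D. Ketover, \emph{Willmore energy and minimal fillings}, arXiv:2610.26331.

\bibitem{Carlotto} A. Carlotto, \emph{There exist no embedded index six minimal surfaces in the round three-sphere}, arXiv:2611.36543.

\bibitem{CH} J. Choe and J. Hoppe, \emph{Some minimal submanifolds generalizing the Clifford torus}, Math. Nachr. \textbf{291} (2018).

\bibitem{CS} H. I. Choi and R. Schoen, \emph{The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature}, Invent. Math. \textbf{81} (1985).

\bibitem{ELMS} D. Eisenbud, H. Lange, G. Martens and F.-O. Schreyer, \emph{The Clifford dimension of a projective curve}, Compositio Math. \textbf{72} (1989).

\bibitem{EM} N. Ejiri and M. Micallef, \emph{Comparison between second variation of area and second variation of energy of a minimal surface}, Adv. Calc. Var. \textbf{1} (2008).

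\bibitem{FS} A. Fraser and R. Schoen, \emph{Stability and largeness for minimal tori in higher codimension}, preprint (2023).

\bibitem{Hartshorne} R. Hartshorne, \emph{Generalized divisors on Gorenstein curves and a theorem of Noether}, J. Math. Kyoto Univ. \textbf{26} (1986).

\bibitem{Karpukhin} M. Karpukhin, \emph{Index of minimal spheres and isoperimetric eigenvalue inequalities}, Invent. Math. \textbf{223} (2021).

\bibitem{Lawson} H. B. Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. \textbf{92} (1970).

\bibitem{Mumford} D. Mumford, \emph{Prym varietie I}, in Contributions to Analysis, Academic Press (1974).

\bibitem{Nagata} M. Nagata, \emph{On self-intersection number of a section on a ruled surface}, Nagoya Math. J. \textbf{37} (1970).

\bibitem{Ros} A. Ros, \emph{One-sided complete stable minimal surfaces}, J. Differential Geom. \textbf{74} (2006).

\bibitem{Savo} A. Savo, \emph{Index bounds for minimal hypersurfaces of the sphere}, Indiana Univ. Math. J. \textbf{59} (2010).

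\bibitem{Simons} J. Simons, \emph{Minimal varieties in Riemannian manifolds}, Ann. of Math. \textbf{88} (1968).

\bibitem{Song} A. Song, \emph{Random harmonic maps into spheres}, arXiv:2402.10287.

\bibitem{Torralbo} F. Torralbo, \emph{Compact minimal surfaces in the Berger spheres}, arXiv:1007.1072.

\end{thebibliography}

\end{document}
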